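\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}

\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{hyp}[equation]{Hypotheses}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{rmk}[equation]{Remark}

\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\CC}{\mathbb C}
\newcommand{\FF}{\mathbb F}
\newcommand{\TT}{\mathbb T}
\newcommand{\CO}{\mathcal O}
\newcommand{\CV}{\mathcal V}
\newcommand{\CH}{\mathcal H}
\newcommand{\CR}{\mathcal R}
\newcommand{\CF}{\mathcal F}
\newcommand{\CE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\fm}{\mathfrak m}
\newcommand{\af}{\mathbf A_f}
\newcommand{\Qbar}{\overline{\QQ}}
\newcommand{\Qpb}{\overline{\QQ}_p}
\newcommand{\hG}{\widehat G}
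\newcommand{\hT}{\widehat T}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Bun}{\mathrm{Bun}}
\newcommand{\Igs}{\mathrm{Igs}}
\newcommand{\Spa}{\mathrm{Spa}}

\begin{document}

\title[Integral cohomology and change of signature]
{Integral cohomology of unitary Shimura varieties and change of signature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the integral \'etale cohomology of the Shimura variety of a
unitary similitude group, localized at a maximal ideal whose residual Galois
representation satisfies an irreducibility and a genericity hypothesis. It is
the tensor product, over the Hecke algebra, of the Galois representation
predicted by Langlands and Kottwitz with a Hecke module that does not depend on
the signature. When there is a definite unitary group with the same finite
ad\`elic points, this module is its space of algebraic modular forms. The level
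is arbitrary, at $p$ as well as away from $p$. The theorem therefore gives an
exact Jacquet--Langlands correspondence for torsion and completed cohomology.

Atanasov and Harris compared different signatures at minimal level and in small
weight, by proving that all the modules concerned are free. Our proof does not
use freeness. It combines the operators that the spectral action provides at
infinitely many auxiliary primes, of all splitting types.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

Let $F$ be a CM field, and consider the $n$-dimensional hermitian spaces over
$F$ that have prescribed completions at the finite places. They are
distinguished by their signatures $r=(r(\tau))$, where $\tau$ runs over a CM
type. The corresponding Shimura varieties $S_r$ have different dimensions
$d_r$, and some of them may be finite sets, but one group $G(\af)$ acts on all
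of them. According to Langlands and Kottwitz, a stable automorphic
representation $\pi$ with Galois representation $\rho$ contributes
\[
\Big(\bigotimes_\tau\wedge^{r(\tau)}\rho_\tau\Big)\otimes\pi_f
\]
to the rational cohomology of $S_r$, up to a twist; here the $\rho_\tau$ are
the conjugates of $\rho$. The second factor does not involve $r$. For the study
of congruences, and for the $p$-adic Langlands program, one wants to know
whether this remains true integrally. The trace formula cannot decide the
question, because it does not see lattices.

In \cite{H13} and \cite{AH}, Harris and Atanasov--Harris approach it through
the Taylor--Wiles method. They assume that the level is minimal and prime to
$p$, and that the weight lies in the range of the Lan--Suh vanishing theorem.
They show that the localized cohomology is then free over the Hecke algebra in
every signature. It follows that the congruence ideal is independent of the
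signature, and that the exterior power relation holds as an isomorphism of free
Hecke modules. At general level the cohomology need not be free, and at
infinite level at $p$ it is a Banach representation of $G(\QQ_p)$ about which
little is known.

The purpose of this paper is to prove the integral formula at every level.
Let $\fm$ be a maximal ideal of the Hecke algebra, of residue characteristic
$p>n$, that satisfies Hypotheses \ref{hyps}. These concern only the image of
the residual representation $\bar\rho$. They hold, for example, if its
projective image lies between $PSL(n,\FF_q)$ and $PGL(n,\FF_q)$ and $p$ exceeds
an explicit bound depending on $n$ and $F$. Let $\TT$ be the big Hecke algebra
at $\fm$, and let $\rho$ now be the Galois representation with coefficients in
$\TT$. We prove the following.
\begin{itemize}
\item There is a single Hecke module $N$ such that, for every signature $r$,
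\[
\varinjlim_K H^{d_r}(S_{r,K},\CO)_\fm\;\simeq\;
\Big(\bigotimes_\tau\wedge_\TT^{r(\tau)}\rho_\tau\Big)\otimes_\TT N
\]
up to an explicit twist, compatibly with the Hecke and Galois actions
(Theorem \ref{main}). If $n$ is odd, or if $\sum r(\tau)$ is even, then $N$ is
the module of algebraic modular forms on a definite unitary group.
\item The same formula holds for completed cohomology and for arbitrary
coefficients. The representations of $G(\QQ_p)$ on Hecke eigenspaces, in
characteristic $0$ or $p$, are thus independent of the signature, apart from
the multiplicity $\prod\binom n{r(\tau)}$. So are Hecke algebras, congruence
modules and Serre weights (Corollary \ref{completed}).
\item In the Fontaine--Laffaille range, the module of integral holomorphic
modular forms on $S_r$ is isomorphic to the corresponding piece of $N$, at any
level prime to $p$ (Corollary \ref{coherent}).
\end{itemize}
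The Shimura varieties need not be compact, and the first factor in the formula
may be residually reducible, as happens for base change forms.

A formula of this shape is expected from the conjectures of Emerton and Zhu
\cite[\S4.7]{Zhu}, \cite[\S9]{EGH}. Over function fields, and with rational
coefficients, it is a theorem of Lafforgue and Zhu \cite{LZ}. For curves, the
factorization with a module that might depend on the curve goes back to
\cite{BLR,Car}; see also \cite{Sch2}. Rational versions in higher dimension are
due to Nekov\'a\v r and Fayad--Nekov\'a\v r \cite{Ne,FN}. Geometric
correspondences between different signatures, modulo an auxiliary prime $\ell$,
were constructed by Helm, Tian--Xiao and Xiao--Zhu \cite{He,TX,XZ}, and are
used with integral coefficients in signature $(n-1,1)$ in \cite{LTXZZ}. The
work closest to ours is that of van Hoften and Sempliner \cite{vHS}. They
interpret these correspondences as isomorphisms of Igusa stacks, and relate the
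cohomology groups by means of the spectral action of Fargues and Scholze
\cite{FS}. Theorem \ref{operators} below is an instance of their method, and we
claim no novelty for it. It rests on the theory of Igusa stacks of
\cite{Zha,DHKZ}.

Two problems have to be solved in order to pass from there to the formula. At a
single prime $\ell$, the spectral action cuts the cohomology into pieces
indexed by weights of the dual group, and identifies certain pieces in
signature $r$ with pieces in signature $r'$. It gives no reason for pieces of
unrelated weights to be isomorphic. That has to come from the global Galois
group, whose group algebra is in general too small to provide it integrally.
Secondly, the operators attached to different primes are constructed in
different characteristics, and come with no relations among them.

We deal with both problems by a congruence. Modulo $p^s$ the coefficient
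system can be changed at will, after shrinking the level at $p$. We choose its
weight so that, by Sen's theorem, the conjugates $\rho_\tau$ are as independent
as possible at \emph{every} classical point. For a dense set of Frobenius
elements, the operators we need then become polynomials in Frobenius after
inverting $p$. This identifies them, while their construction shows that they
are integral. The totally split primes yield an action of a full matrix algebra
over $\TT$, hence a factorization with some module $N_r$. The remaining primes
yield isomorphisms between powers of $N_r/p^s$ and of $N_{r'}/p^s$, and the
Krull--Schmidt theorem removes the exponents.

The isomorphism $N_r\simeq N_{r'}$ obtained in this way is not canonical. In
particular it does not imply integral relations between Petersson norms, which
we do not prove. We also describe the Galois action only over the Galois
closure of $F$.

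The first two sections fix notation, state the main theorem and choose the
weight. Section \ref{aux} introduces the operators at an auxiliary prime. The
factorization is proved in \S\ref{galois}, the independence of the signature in
\S\ref{change}, and the applications in \S\ref{consequences}. The construction
of the operators, which uses a different language from the rest of the paper,
is postponed to \S\ref{igusa}. An appendix verifies the hypotheses when the
image is large.

\subsection*{Conventions}
We fix $F\subset\Qbar\subset\CC$ and an isomorphism $\CC\simeq\Qpb$. Let $F^+$
be the maximal totally real subfield of $F$, let $L$ be the Galois closure of
$F$ over $\QQ$, and put
\[
\Gamma_\QQ=\Gal(\Qbar/\QQ),\qquad \Gamma=\Gal(\Qbar/L).
\]
Let $\Sigma=\Hom(F,\Qbar)$ and let $\Phi\subset\Sigma$ be a CM type. Extend
each $\tau\in\Sigma$ to $\tilde\tau\in\Gamma_\QQ$. For a representation $\rho$
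of $\Gamma$, put $\rho_\tau(\gamma)=\rho(\tilde\tau^{-1}\gamma\tilde\tau)$.

Throughout, $p>n\geq2$, and $\CO\subset\Qpb$ is the integer ring of a finite
extension of $\QQ_p$, with residue field $k$. We take $\CO$ so large that
$\CO[1/p]$ contains $L$ and $\sqrt\ell$ for all primes $\ell\neq p$, and that
$k$ contains the residual Hecke eigenvalues and the eigenvalues of $\bar\rho$.
Cohomology of a variety means \'etale cohomology over $\Qbar$, unless the
coefficients are coherent.

\section{Unitary Shimura varieties of varying signature}

\subsection{Signatures}
A \emph{signature} is a function $r:\Phi\to\{0,\dots,n\}$. We write
\[
|r|=\sum_{\tau\in\Phi}r(\tau),\qquad
d_r=\sum_{\tau\in\Phi}r(\tau)(n-r(\tau)).
\]
A hermitian space of dimension $n$ over $F$ has signature $r$ if it has
$r(\tau)$ negative eigenvalues at $\tau$. Fix such a space $V$, and let $G$ be
its group of unitary similitudes with rational multiplier. Let $\CR$ be the set
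of signatures for which $|r|$ has the same parity as it has for $V$. By
Landherr's theorem, these are the signatures of the spaces $V_r$ that admit an
isometry $V_r\otimes\af\simeq V\otimes\af$. We fix such isometries. They
identify the finite ad\`elic points of the similitude group $G_r$ of $V_r$ with
$G(\af)$.

The set $\CR$ contains a \emph{definite} signature, one with all
$r(\tau)\in\{0,n\}$, unless $n$ is even and the $|r|$ are odd. In that case it
contains the signatures with $|r|=1$, which give ball quotients.

Multiplying the hermitian forms by a totally imaginary element adapted to
$\Phi$, we obtain PEL data. For neat $K\subset G(\af)$, let $S_{r,K}$ be the
Shimura variety and $M_{r,K}$ the PEL moduli space, both over $L$. They have
dimension $d_r$. For definite $r$ we have
$S_{r,K}(\Qbar)=G_r(\QQ)\backslash G(\af)/K$. By \cite[\S\S7--8]{Ko}, the tower
$M_r$ with its Hecke action is a disjoint union of $h$ copies of $S_r$. Here
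$h=1$ for even $n$, and $h=|\ker^1(\QQ,Z)|$ for odd $n$, where $Z$ is the
common center of the $G_r$. Thus $h$ does not depend on $r$.

\subsection{The dual group}\label{dual}
The dual group of each $G_r$ is
\[
\hG=GL(1)\times\prod_{\tau\in\Phi}GL(n),
\]
which we view over $\CO$, with diagonal torus $\hT$. Let $\epsilon_0$ be the
projection to $GL(1)$. For $\tau\in\Phi$, let $U_\tau$ be the standard
representation of the $\tau$-th factor, with weights
$\epsilon_{\tau,1},\dots,\epsilon_{\tau,n}$. Put
\[
U_{\bar\tau}=U_\tau^\vee,\qquad
\epsilon_{\bar\tau,i}=-\epsilon_{\tau,n+1-i}.
\]
Let $X$ be the lattice spanned by the $\epsilon_{\tau,i}$. The group
$\Gal(L/\QQ)$ acts on $\hG$ by pinned automorphisms. It preserves $X$, and
\begin{equation}\label{action}
\sigma\epsilon_{\tau,i}=\epsilon_{\sigma\tau,i}\qquad(\tau\in\Sigma).
\end{equation}
The Hodge cocharacter of $S_r$ is the highest weight of the minuscule
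representation
\[
R_r=\epsilon_0\otimes\bigotimes_{\tau\in\Phi}\wedge^{r(\tau)}U_\tau .
\]
Its weights, each of multiplicity one, are
\begin{equation}\label{weights}
\epsilon_0+\sum_{\tau\in\Phi}\sum_{i\in I_\tau}\epsilon_{\tau,i},
\qquad I_\tau\subset\{1,\dots,n\},\quad |I_\tau|=r(\tau).
\end{equation}

\subsection{Level subgroups and Satake parameters}
Fix a finite set $S$ of primes containing $2$, $p$ and the primes at which the
PEL datum is ramified, and a hyperspecial subgroup $K^S\subset G(\af^S)$. Let
$G_S=\prod_{q\in S}G(\QQ_q)$. A \emph{level} is a neat subgroup $K=K_SK^S$,
where $K_S\subset G_S$ is a product of arbitrary compact open subgroups. Let
$T^S$ be the spherical Hecke algebra of $G(\af^S)$ over $\CO$.

For $g\in\Gamma_\QQ$ we always write $\sigma$ for its image in $\Gal(L/\QQ)$
and $m$ for the order of $\sigma$, so that $g^m\in\Gamma$. We call $g$ a
\emph{Frobenius element} if it lifts the geometric Frobenius in a decomposition
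group at some prime $\ell\notin S$. Such elements are dense in $\Gamma_\QQ$. A
character $x:T^S\to\Qpb$ then has a Satake parameter $t_x\in\hG(\Qpb)\sigma$,
which we may take in $\hT(\Qpb)\sigma$. Note that $t_x^m\in\hG(\Qpb)$.

\begin{rmk}\label{signs}
The sign conventions in the literature differ by the Chevalley involution of
$\hG$. We normalize parameters so that the Eichler--Shimura polynomial of $g^m$
on the cohomology of $S_r$ is the characteristic polynomial of
$\ell^{md_r/2}R_r(t_x^m)$. The other convention replaces $\rho$ below by its
complex conjugate and $\chi$ by its inverse.
\end{rmk}

\section{Hecke algebras and Galois representations}

\subsection{The residual representation}
For a Frobenius element $g$ and $\tau\in\Sigma$, let $P_{g,\tau}\in T^S[Y]$ be
the polynomial that specializes at each $x$ to the characteristic polynomial of
$\ell^{m(n-1)/2}U_\tau(t_x^m)$. A representation $\rho$ of $\Gamma$ over a
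$T^S$-algebra is \emph{attached} to that algebra if $\rho_\tau(g^m)$ has
characteristic polynomial $P_{g,\tau}$ for all $g$ and $\tau$. We use the
following known results.

\begin{thm}\label{reps}
{\rm(i)} Let $x:T^S\to\Qpb$ occur in the cuspidal cohomology of some $S_{r,K}$,
with coefficients of regular highest weight $\kappa=(\kappa_{\tau,i})$. Then a
semisimple representation $\rho_x$ is attached to $x$. It extends to
$\Gal(\Qbar/F)$, and $\rho_{x,\bar\tau}\simeq\rho_{x,\tau}^\vee(1-n)$. At the
chosen $p$-adic place, $\rho_{x,\tau}$ is Hodge--Tate, and its weights are the
$\kappa_{\tau,i}-i$, up to a translation and a sign fixed by the conventions.

{\rm(ii)} A semisimple representation $\bar\rho$, with the same extension and
duality properties, is attached to each maximal ideal of $T^S$ in the support
of $H^\bullet(S_{r,K},k)$.
\end{thm}

Part (i) combines base change \cite{Lab,Shi} with \cite{CH}, and part (ii)
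follows from \cite{Sch}; compare \cite[\S2.2]{AH}. We fix a maximal ideal $\fm$
as in (ii), for some $r\in\CR$, and assume from now on:

\begin{hyp}\label{hyps}\leavevmode
\begin{itemize}
\item[(a)] The representation $\bar\rho$ of $\Gamma$ is absolutely irreducible,
and is not induced, over $\bar k$, from a proper subgroup.
\item[(b)] Every $\sigma\in\Gal(L/\QQ)$ has a lift $g\in\Gamma_\QQ$ such that
each $\bar\rho_\tau(g^m)$ has $n$ distinct eigenvalues.
\item[(c)] For $\sigma=1$, the element $g$ in {\rm(b)} can be chosen so that no
ratio of two different eigenvalues of a $\bar\rho_\tau(g)$ equals the value at
$g$ of the mod $p$ cyclotomic character.
\end{itemize}
\end{hyp}

The conditions on $g$ are open, so they are satisfied by Frobenius elements.
Condition (c) says that $\fm$ is decomposed generic in the sense of
\cite{CS17}.

\begin{prop}\label{vanishing}
For all $r\in\CR$ and all levels $K$, we have
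$H^i_c(S_{r,K},k)_\fm=H^i(S_{r,K},k)_\fm$, and this group vanishes for
$i\neq d_r$.
\end{prop}

\begin{proof}
The first assertion is the usual consequence of irreducibility. By the analysis
of the Borel--Serre boundary in \cite[\S\S3--4]{NT}, an eigensystem in the
boundary cohomology is the Satake transform of a mod $p$ eigensystem for a
proper Levi subgroup. That subgroup is a product of general linear groups over
$F$ and a smaller unitary similitude group. Each factor carries Galois
representations by \cite{Sch}, and $\bar\rho$ would be a sum of at least two of
their twists and conjugate duals. This contradicts (a).

For a Shimura variety of PEL type A and an ideal that is generic at a totally
split prime, $H^i_\fm$ vanishes for $i<d_r$ and $H^i_{c,\fm}$ vanishes for
$i>d_r$. This is the theorem of Caraiani--Scholze \cite{CS17,CS24}, as extended
by Koshikawa, Santos, Hamann--Lee and Yang--Zhu; see \cite{HL,YZ}. It applies
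by (c).
\end{proof}

\subsection{The big Hecke algebra}
It is convenient to work with the moduli spaces. Put
\[
H_r(K)=H^{d_r}(M_{r,K},\CO)_\fm,\qquad H_r=\varinjlim_K H_r(K),
\]
and let $\widetilde H_r(K^p)$ be the $p$-adic completion of
$\varinjlim_{K_p}H_r(K_pK^p)$. When the subscript $r$ is omitted, we mean the
direct sum over $\CR$. By Proposition \ref{vanishing} and the
Hochschild--Serre spectral sequence, $H_r(K)=H_r^{K_S}$ is free over $\CO$. Its
reduction modulo $p^s$ is $H^{d_r}(M_{r,K},\CO/p^s)_\fm$, and it injects into
the corresponding group at any smaller level. If $W$ is a finitely generated
$\CO$-module with a continuous action of $K_p$, then likewise
\begin{equation}\label{coeff}
H_r(K,W):=H^{d_r}(M_{r,K},W)_\fm=(\widetilde H_r(K^p)\otimes W)^{K_p}.
\end{equation}

Let $\TT$ be the inverse limit over $K$ and $s$ of the images of $T^S$ in
$\End(H(K)/p^s)$. It is a profinite local $\CO$-algebra. Let $\TT(K,W)$ be its
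image in $\End(H(K,W))$.

Suppose that $W$ is a lattice in an algebraic representation of regular highest
weight. Then $H(K,W)$ is $\CO$-free, and $H(K,W)[1/p]$ is interior cohomology,
hence cuspidal. So $\TT(K,W)$ is reduced, and finite and flat over $\CO$. Its
homomorphisms $x$ to $\Qpb$ will be called its \emph{points}.

Given $K$ and $s$, an \emph{auxiliary level} is a level $K'=K'_pK^p\subset K$
such that $K'_p$ preserves $W$ and acts trivially on $W/p^s$. We then have
\begin{equation}\label{congruence}
(H(K)/p^s)\otimes W\subset(H(K')/p^s)\otimes W=H(K',W)/p^s .
\end{equation}
Thus every finite quotient in the definition of $\TT$ is a quotient of some
$\TT(K',W)$. By Theorem \ref{reps} and the Chebotarev theorem, the $\rho_x$
define an $n$-dimensional determinant of $\Gamma$ over each $\TT(K',W)$, and
hence over $\TT$. By Hypothesis (a) and \cite[Theorem 2.22]{Ch}, it comes from
a continuous representation
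\[
\rho:\Gamma\to GL(n,\TT),
\]
which is attached to $\TT$.

We can regard $\epsilon_0$ as a cocharacter of $Z$ defined over $L$. Its reflex
norm and class field theory give a homomorphism $\Gamma\to Z(\af)/Z(\QQ)$,
and the latter group acts on the towers. We obtain a character $\chi$ of
$\Gamma$, normalized so that, for a Frobenius element $g$, $\chi(g^m)$ is the
central Hecke operator with eigenvalues $\epsilon_0(t_x^m)$. By density, $\chi$
takes values in $\TT^\times$. Define
\begin{equation}\label{Vr}
\CV_r=\chi\otimes\bigotimes_{\tau\in\Phi}
\big(\wedge^{r(\tau)}\rho_\tau\big)\big(\tfrac12r(\tau)(r(\tau)-1)\big),
\end{equation}
where the tensor operations are over $\TT$ and the parenthesis is a Tate twist.
The underlying module of $\CV_r$ is $R_r\otimes\TT$. The twist is chosen so
that, for each Frobenius element $g$ and each point $x$,
\begin{equation}\label{charpoly}
\det\big(Y-\CV_{r,x}(g^m)\big)=\det\big(Y-\ell^{md_r/2}R_r(t_x^m)\big).
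\end{equation}

\begin{thm}\label{main}
Assume Hypotheses \ref{hyps}. There is a smooth $\TT[G_S]$-module $N$ such
that, for every $r\in\CR$,
\[
\varinjlim_K H^{d_r}(S_{r,K},\CO)_\fm\;\simeq\;\CV_r\otimes_\TT N
\]
as $\TT[\Gamma\times G_S]$-modules. Here $\Gamma$ acts on the first factor and
$G_S$ on the second. If $r_0\in\CR$ is definite, then
\[
N\simeq C^\infty\big(G_{r_0}(\QQ)\backslash G(\af)/K^S,\CO\big)_\fm .
\]
\end{thm}

The last assertion follows from the first, since $\CV_{r_0}$ has rank one. The
proof of the first is completed in \S\ref{end}.

\subsection{Choice of a weight}

\begin{lem}\label{weight}
There is a regular dominant weight $\kappa$ with the following property. If $W$
is a lattice of highest weight $\kappa$ and $x$ is a point of some $\TT(K,W)$,
then the homomorphism
\[
\psi_x=(\rho_{x,\tau})_{\tau\in\Phi}:\Gamma\to\hG_{\rm ad}(\Qpb)
=\prod_{\tau\in\Phi}PGL(n,\Qpb)
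\]
has Zariski dense image.
\end{lem}

\begin{proof}
Let $\kappa$ be any regular dominant weight. By Hypothesis (a),
$\rho_{x,\tau}$ is irreducible and not induced. By Clifford theory, its
restriction to an open normal subgroup is isotypic. Since the Hodge--Tate
weights are distinct, that restriction is irreducible. The Zariski closure of
the image of $\Gamma$ in $\prod GL(n)$ is therefore reductive, and the center
of its identity component is scalar in each factor. So the Lie algebra
$\mathfrak h$ of the closure of $\psi_x(\Gamma)$ is a semisimple subalgebra of
$\mathfrak g=\bigoplus_\Phi\mathfrak{sl}(n)$.

There are finitely many conjugacy classes of semisimple subalgebras of
$\mathfrak g$. A proper one has smaller rank than $\mathfrak g$, because a
reductive subalgebra of maximal rank in type $A$ is a Levi subalgebra. Hence
the diagonal elements of $\mathfrak g$ that are conjugate into a proper
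semisimple subalgebra lie in a finite union $\mathfrak y$ of proper linear
subspaces. This union depends only on $\mathfrak g$.

By Sen's theorem \cite{Sen}, $\mathfrak h\otimes\CC_p$ contains the
Hodge--Tate operator. Up to sign, this operator is conjugate to the traceless
part of $(\mathrm{diag}(\kappa_{\tau,i}-i))_\tau$. Regular dominant weights are
Zariski dense, so we can choose $\kappa$ for which this element lies outside
$\mathfrak y$. Then $\mathfrak h=\mathfrak g$ for all $K$ and $x$.
\end{proof}

Until the end of \S\ref{change}, $W$ is a fixed lattice with this highest
weight.

\section{Auxiliary primes}\label{aux}

\subsection{Operators attached to a Frobenius element}
Let $g$ be a Frobenius element at $\ell$. The group $\hG$ acts by conjugation
on the $\CO$-scheme $\hG\sigma$. A representation $R$ of $\hG$ defines an
equivariant vector bundle $\widetilde R$ on this scheme. Put
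\[
A=\CO[\hG\sigma]^{\hG},\qquad
B=\End_{\hG}\Big(\bigoplus_{r\in\CR}\widetilde R_r\Big).
\]
Concretely, $B$ is the $A$-algebra of equivariant morphisms
$\hG\sigma\to\End(\bigoplus R_r)$. Let $\varphi_r\in B$ be the endomorphism
$t\mapsto R_r(t^m)$ of $\widetilde R_r$.

\begin{thm}\label{operators}
The algebra $B$ acts on $H=\bigoplus_rH_r$, commuting with $G_S$ and $\TT$, in
such a way that:
\begin{itemize}
\item[(i)] the projector onto $\widetilde R_r$ acts as the projector onto
$H_r$;
\item[(ii)] $a\in A$ acts as the element of $T^S$ whose value at each character
$x$ is $a(t_x)$;
\item[(iii)] $\varphi_r$ acts on $H_r$ as $\ell^{-md_r/2}g^m$.
\end{itemize}
\end{thm}

The proof is given in \S\ref{igusa}. By \eqref{coeff}, $B$ also acts on the
modules $H(K,W)$, with the same properties.

The following notion will carry information from weight $W$ back to constant
coefficients. Let $\CH(K)=\TT\otimes\CO[K_S\backslash G_S/K_S]$ be the full
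Hecke algebra of level $K$.

\begin{defn}\label{descends}
Let $K'$ be an auxiliary level for $(K,s)$. An endomorphism $u$ of $H(K',W)$
\emph{descends} if its reduction modulo $p^s$ preserves the submodule
$(H(K)/p^s)\otimes W$ of \eqref{congruence} and acts on it as $\bar u\otimes1$,
where $\bar u$ is $\CH(K)$-linear.
\end{defn}

The endomorphisms that descend form a ring, and $u\mapsto\bar u$ is a ring
homomorphism. The elements of $\TT$, of $\Gamma$, and of the algebra $B$
attached to any $g$ all descend, and $\bar u$ is then their natural action on
$H(K)/p^s$.

\subsection{Separating elements}
Fix $\sigma$, and let $\mathrm N=1+\sigma+\dots+\sigma^{m-1}$. Call two weights
of $\hT$ \emph{$\sigma$-equivalent} if their difference lies in $(1-\sigma)X$.

Two weights $\nu,\nu'$ of the same $R_r$ are $\sigma$-equivalent if and only if
$\mathrm N\nu=\mathrm N\nu'$. Indeed, $\nu-\nu'$ lies in the root lattice. This
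has a basis permuted by $\sigma$, so on it the kernel of $\mathrm N$ is the
image of $1-\sigma$. Let $c_r(\sigma)$ be the number of classes of weights of
$R_r$. For $t_0\in\hT$ we have $\nu((t_0\sigma)^m)=(\mathrm N\nu)(t_0)$. Hence
$R_r((t_0\sigma)^m)$ has at most $c_r(\sigma)$ distinct eigenvalues, with
equality for generic $t_0$.

\begin{defn}
An element $g\in\Gamma_\QQ$ is \emph{separating at level $K$} if
$\CV_{r,x}(g^m)$ has at least $c_r(\sigma)$ distinct eigenvalues, for every
$r\in\CR$ and every point $x$ of $\TT(K,W)$.
\end{defn}

For $\sigma=1$ this means that the $\CV_{r,x}(g)$ have no repeated eigenvalue.

\begin{lem}\label{separating}
The elements that are separating at a given level form a dense open subset of
$\Gamma_\QQ$.
\end{lem}

\begin{proof}
There are finitely many pairs $(r,x)$, and each imposes an open condition. It
is enough to prove density for one pair.

Let $g\in\Gamma_\QQ$. The representation
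$\gamma\mapsto\rho_{x,\tau}(g\gamma g^{-1})$ is isomorphic to
$\rho_{x,\sigma^{-1}\tau}$. In view of \eqref{action} and the duality in
Theorem \ref{reps}, there is $u\in\hG_{\rm ad}(\Qpb)$ such that
\[
\psi_x(g\gamma g^{-1})=(u\sigma)\psi_x(\gamma)(u\sigma)^{-1}
\qquad(\gamma\in\Gamma).
\]
The elements $\psi_x(g^m)$ and $(u\sigma)^m$ of $\hG_{\rm ad}$ induce the same
automorphism of the dense subgroup $\psi_x(\Gamma)$, so they are equal.
Applying this to $\gamma g$ gives
\[
\psi_x((\gamma g)^m)=(\psi_x(\gamma)u\sigma)^m\qquad(\gamma\in\Gamma).
\]
The number of eigenvalues of an element of $\hG$ on $R_r$ depends only on its
image in $\hG_{\rm ad}$. The $v\in\hG_{\rm ad}$ for which $(v\sigma)^m$ has at
least $c_r(\sigma)$ eigenvalues form a Zariski open set, which is non-empty by
the discussion above. By Lemma \ref{weight}, every open subgroup of $\Gamma$
has dense image in the connected group $\hG_{\rm ad}$. So there are $\gamma$
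arbitrarily close to $1$ with $\psi_x(\gamma)u$ in this set.
\end{proof}

\section{Factorization of the Galois action}\label{galois}

\subsection{Review of a theorem of Nekov\'a\v r}
The next lemma is a form of the criterion in \cite{Ne}, which generalizes
\cite{BLR}. We include the short proof.

\begin{lem}\label{nekovar}
Let a group $\Gamma$ act on finite-dimensional $\Qpb$-vector spaces $E$ and
$E'$. Suppose that the Zariski closure $C$ of its image in $GL(E)$ satisfies
$C_1\subset C\subset\mathbb G_m\cdot C_1$, where $C_1$ is connected semisimple
and acts on $E$ by an irreducible minuscule representation. Suppose also that
each $\gamma\in\Gamma$, acting on $E'$, is annihilated by its characteristic
polynomial on $E$. Then $E'$ is a direct sum of copies of $E$.
\end{lem}

\begin{proof}
Let $C'$ be the closure of the image of $\Gamma$ in $GL(E)\times GL(E')$. The
polynomial identity holds on $C'$. The kernel $J$ of $C'\to C$ is therefore
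unipotent. Since $C$ is reductive, we can choose a Levi decomposition
$C'=J\rtimes C$.

The identity shows that the weights of $C_1$ on $E'$ are among its weights on
$E$, and that the scalars in $C$ act on $E'$ as they do on $E$. As $E$ is
minuscule, $E'$ is a sum of copies of $E$ as a representation of $C$.

The weights of $C_1$ on $\mathrm{Lie}\,J\subset\End(E')$ thus lie in the root
lattice. If $J\neq1$, there is consequently a non-zero $y\in\mathrm{Lie}\,J$ of
weight zero. Let $t$ be an element of the maximal torus with distinct
eigenvalues on $E$. Then $t\exp(y)$ is not semisimple on $E'$, but it is
annihilated by a separable polynomial. This is a contradiction, so $J=1$.
\end{proof}

\subsection{The integral statement}

\begin{prop}\label{matrix}
The action of $\TT[\Gamma]$ on $H_r$ extends to an action of
$\End_\TT(\CV_r)$ that commutes with $G_S$. Consequently
\[
H_r\simeq\CV_r\otimes_\TT N_r,\qquad N_r=\Hom_{\End_\TT(\CV_r)}(\CV_r,H_r).
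\]
\end{prop}

\begin{proof}
Fix $(K,s)$ and an auxiliary level $K'$. Write $T_1=\TT(K',W)$,
$H_1=H_r(K',W)$ and $\CV_1=\CV_r\otimes_\TT T_1$.

\emph{Step 1: the rational action.} Let $x$ be a point of $T_1$ and let $g$ be
a Frobenius element with $\sigma=1$. Apply the Cayley--Hamilton theorem to
$\varphi_r$. By Theorem \ref{operators} and \eqref{charpoly}, the
characteristic polynomial of $\CV_{r,x}(g)$ annihilates $g$ on
$H_{1,x}=H_1\otimes_{T_1,x}\Qpb$. By density the same holds for every element
of $\Gamma$. By Lemma \ref{weight}, the closure of the image of $\Gamma$ under
$(\rho_{x,\tau})_{\tau\in\Phi}$ contains $\prod SL(n)$. So $\CV_{r,x}$ is
irreducible, and by Lemma \ref{nekovar} $H_{1,x}$ is a sum of copies of it. It
follows that
\begin{equation}\label{surj}
T_1[1/p][\Gamma]\longrightarrow\End_{T_1}(\CV_1)[1/p]
\end{equation}
is surjective and that its kernel annihilates $H_1[1/p]$. Thus
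$\End_{T_1}(\CV_1)[1/p]$ acts on $H_1[1/p]$.

\emph{Step 2: comparison with the operators at a split prime.} For
$\tau\in\Phi$, let
\[
D_\tau:\End(U_\tau)\to\End(R_r)
\]
be the action of the Lie algebra of the $\tau$-th factor of $\hG$. Let $g$ be a
Frobenius element with $\sigma=1$ that is separating at level $K'$. Define
$b_\tau\in B$ by $b_\tau(t)=D_\tau(U_\tau(t))$. We claim that
\begin{equation}\label{key}
D_\tau(\rho_\tau(g))=\ell^{(n-1)/2}\,b_\tau\quad\text{on }H_1[1/p],
\end{equation}
where the left side acts by Step 1 and the right side by Theorem
\ref{operators}.

Let $\Delta\in A$ be the discriminant of the characteristic polynomial of
$\varphi_r$. It is the determinant of the matrix
$(\mathrm{tr}\,\varphi_r^{i+j})_{0\leq i,j<\dim R_r}$. The endomorphism $b_\tau$
commutes with $\varphi_r$, so it is a polynomial in $\varphi_r$ on the dense
open set $\Delta\neq0$. Since $\mathrm{tr}(b_\tau\varphi_r^i)\in A$, Cramer's
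rule gives $Q\in A[Y]$ such that
\begin{equation}\label{cramer}
\Delta\,b_\tau=Q(\varphi_r)\quad\text{in }B.
\end{equation}
As $g$ is separating, $\Delta(t_x)\neq0$ for every point $x$. So $b_\tau$ acts
on $H_{1,x}$ as $\Delta(t_x)^{-1}Q_x(\ell^{-d_r/2}g)$, where $Q_x$ is the value
of $Q$ at $t_x$. Now consider
\[
t=\big(\chi_x(g),(\ell^{(1-n)/2}\rho_{x,\tau}(g))_{\tau\in\Phi}\big)
\in\hG(\Qpb).
\]
Invariant functions take the same values at $t$ and at $t_x$, and
$R_r(t)=\ell^{-d_r/2}\CV_{r,x}(g)$. Evaluating \eqref{cramer} at $t$ shows that
$\Delta(t_x)^{-1}Q_x(\ell^{-d_r/2}g)$ acts on $\CV_{r,x}$ as
$D_\tau(U_\tau(t))$. This proves \eqref{key}.

\emph{Step 3: integrality.} The elements $g$ of Step 2 are dense in $\Gamma$,
by Lemma \ref{separating}. By Hypothesis (a) and Nakayama's lemma, their images
under $\rho_\tau$ span $M_n(\TT)$ over $\TT$. Moreover, the $D_\tau(M_n(\TT))$
generate $\End_\TT(\CV_r)$ as a $\TT$-algebra. Indeed, products of the
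idempotents $D_\tau(E_{ii})$ and $1-D_\tau(E_{ii})$ give the projectors onto
the weight lines, and products of the $D_\tau(E_{ij})$ carry any standard basis
vector to any other, up to sign.

Thus the left sides of \eqref{key} generate $\End_\TT(\CV_r)$ over $\TT$. The
right sides preserve $H_1$ and descend. Hence $\End_\TT(\CV_r)$ acts on $H_1$
by endomorphisms that descend. We obtain an $\CH(K)$-linear action on
$H_r(K)/p^s$, which extends that of $\Gamma$ and satisfies \eqref{key}.

\emph{Step 4: passage to the limit.} Given two choices of $(K,s,K')$, the
Frobenius elements in $\Gamma$ that are separating at both auxiliary levels are
still dense, so the operators \eqref{key} attached to them still generate. The
$b_\tau$ act on all of $H_r$ and commute with $G_S$. The actions of Step 3 are
therefore independent of $K'$, and compatible with changes of $K$ and $s$ and
with translation by $G_S$. This gives the action on $H_r$. The last assertion
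is Morita equivalence.
\end{proof}

\section{Change of signature}\label{change}

Write $N_r(K)=N_r^{K_S}$. Say that $r,r'\in\CR$ are \emph{linked} if, for some
$\sigma\in\Gal(L/\QQ)$, a weight of $R_r$ is $\sigma$-equivalent to a weight of
$R_{r'}$.

\begin{lem}\label{chain}
Any two elements of $\CR$ are joined by a chain of linked signatures.
\end{lem}

\begin{proof}
We use \eqref{weights} and the transitivity of $\Gal(L/\QQ)$ on $\Sigma$.
Suppose that $r'$ is obtained from $r$ by subtracting $1$ at $\tau$ and then
$1$ at $\tau'$, where $\tau=\tau'$ is allowed. Choose $\sigma$ with
$\sigma\tau=\bar\tau'$. Then
\[
(1-\sigma)\epsilon_{\tau,1}=\epsilon_{\tau,1}+\epsilon_{\tau',n}.
\]
Subtracting this from a weight of $R_r$ with $1\in I_\tau$ and
$n\in I_{\tau'}$ gives a weight of $R_{r'}$. So $r$ and $r'$ are linked. By
repeating this step we reach a signature with $|r|\leq1$.

The parity of $|r|$ is constant on $\CR$, so it remains to link two signatures
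with $|r|=1$, supported at $\tau$ and $\tau'$. The weights
$\epsilon_0+\epsilon_{\tau,1}$ and $\epsilon_0+\epsilon_{\tau',1}$ are
$\sigma$-equivalent whenever $\sigma\tau=\tau'$.
\end{proof}

\begin{prop}\label{linked}
If $r$ and $r'$ are linked, then $N_r(K)/p^s\simeq N_{r'}(K)/p^s$ as
$\CH(K)$-modules, for all $K$ and $s$.
\end{prop}

\begin{proof}
Let $K'$ be an auxiliary level and put $T_1=\TT(K',W)$. We may assume that
$T_1\neq0$. Let $\sigma$ be the element that links $r$ and $r'$. By Hypothesis
(b) and Lemma \ref{separating}, there is a Frobenius element $g$ above $\sigma$
that is separating at level $K'$, and such that each $\bar\rho_\tau(g^m)$ has
distinct eigenvalues. Let $A$ and $B$ be the algebras attached to $g$.

The finitely generated $\CO$-algebra $A$ maps to the complete local ring $T_1$.
Let $\widehat A$ be its completion at the preimage of the maximal ideal. Then
$A$ and $\widehat A$ have the same image in $T_1$. So
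$\widehat B=B\otimes_A\widehat A$ acts on $H(K',W)$, by endomorphisms that
descend. By flat base change, $\widehat B$ is the algebra of equivariant
endomorphisms of $\bigoplus\widetilde R_r$ over
$\hG\sigma\times_{\mathrm{Spec}\,A}\mathrm{Spec}\,\widehat A$. We work with
equivariant bundles on this scheme.

\emph{Step 1: decomposition into line bundles.} For $\tau\in\Sigma$, choose an
$\CO$-linear isomorphism $j:U_\tau\to U_{\sigma\tau}$ with
$jU_\tau(v)=U_{\sigma\tau}(\sigma(v))j$ for $v\in\hG$; it exists by
\eqref{action}. The formula $u\sigma\mapsto U_{\sigma\tau}(u)j$ defines an
equivariant isomorphism
\begin{equation}\label{shift}
\widetilde U_\tau\simeq\widetilde U_{\sigma\tau}.
\end{equation}
Since $t^m\in\hG$ centralizes $t$, this isomorphism intertwines the
endomorphisms given by $t^m$ on the two sides.

The characteristic polynomial of $t^m$ on $\widetilde U_\tau$ has distinct
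roots in $k$. By Hensel's lemma it has roots $\alpha_{\tau,i}\in\widehat A$,
and $\widetilde U_\tau$ is the sum of the corresponding eigenbundles
$\cL_{\tau,i}$, each of rank one. To number the roots, fix a point $x$ of
$T_1$, write $t_x=t_0\sigma$ with $t_0\in\hT$, and require that
$x(\alpha_{\tau,i})=(\mathrm N\epsilon_{\tau,i})(t_0)$. As $x$ is injective on
the roots of each polynomial, we get
\[
\alpha_{\sigma\tau,i}=\alpha_{\tau,i},\qquad
\alpha_{\bar\tau,n+1-i}=\alpha_{\tau,i}^{-1}.
\]
By \eqref{shift} and duality, we then have
$\cL_{\sigma\tau,i}\simeq\cL_{\tau,i}$ and
$\cL_{\bar\tau,n+1-i}\simeq\cL_{\tau,i}^{-1}$. In other words,
$\epsilon_{\tau,i}\mapsto(\alpha_{\tau,i},\cL_{\tau,i})$ defines a homomorphism
from $X/(1-\sigma)X$ to the product of $\widehat A^\times$ and the equivariant
Picard group.

Taking exterior powers and twisting by $\epsilon_0$, we obtain
\[
\widetilde R_r=\bigoplus_\nu\cL_\nu,
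\]
where $\nu$ runs over the weights of $R_r$ and $\varphi_r$ acts on the line
bundle $\cL_\nu$ by a scalar $a_\nu\in\widehat A$. Both $a_\nu$ and the
isomorphism class of $\cL_\nu$ depend only on the $\sigma$-equivalence class of
$\nu$, even when $r$ varies. Let $e_\nu\in\widehat B$ be the projector onto
$\cL_\nu$, and put
\[
F_\nu=e_\nu(H_r(K)/p^s).
\]
An isomorphism $\cL_\nu\simeq\cL_{\nu'}$ and its inverse are elements of
$\widehat B$. Hence
\begin{equation}\label{Fnu}
F_\nu\simeq F_{\nu'}\text{ over }\CH(K)
\quad\text{if $\nu$ and $\nu'$ are $\sigma$-equivalent.}
\end{equation}
It now suffices to prove that $F_\nu\simeq N_r(K)/p^s$ for every weight $\nu$
of $R_r$, the argument for $r'$ being the same.

\emph{Step 2: the projector onto a class.} Let $c$ be the set of weights of
$R_r$ that are $\sigma$-equivalent to $\nu$, and let
$e_c=\sum_{\nu'\in c}e_{\nu'}$. Let $y$ be any point of $T_1$. By
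\eqref{charpoly}, the characteristic polynomial of
$\ell^{-md_r/2}\CV_{r,y}(g^m)$ is $\prod_{\nu'}(Y-y(a_{\nu'}))$. It has at
least $c_r(\sigma)$ distinct roots, because $g$ is separating. So inequivalent
weights give different roots.

Consequently there is $f\in T_1[1/p][Y]$ such that, at every $y$, the operator
$f(\ell^{-md_r/2}g^m)$ on $\CV_{r,y}$ is the projector onto the generalized
eigenspace for $y(a_\nu)$. It defines an idempotent
\[
e\in\End_{T_1}(\CV_r\otimes_\TT T_1)[1/p]
\]
of constant rank $|c|$. The value $f(a_{\nu'})$ is $1$ for $\nu'\in c$ and $0$
otherwise. By Theorem \ref{operators} (iii), $e$ therefore acts on
$H_r(K',W)[1/p]$ as $e_c$.

\emph{Step 3: the image of the projector.} The proof of Proposition
\ref{matrix} shows that $\End_\TT(\CV_r)$ acts on $H_r(K',W)$ by endomorphisms
that descend. Choosing a basis of $\CV_r$, write $H_r(K',W)=N_1^{\oplus D}$,
where $D=\dim R_r$. The matrix entries of $e$ lie in $T_1[1/p]$. Their action
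is obtained from $e_c$ by composing with matrix units and adding. So they
preserve $N_1$, and their diagonal action on $N_1^{\oplus D}$ descends.

Let $T_2\subset\End_\CO(N_1)$ be the algebra generated by $T_1$ and these
entries. It is commutative, finite and flat over $\CO$, and it acts
$\CH(K)$-linearly on $N_r(K)/p^s$. The idempotent $e\in M_D(T_2)$ has rank
$|c|$ after inverting $p$, hence at every point of $\mathrm{Spec}\,T_2$. Since
$T_2$ is semilocal, $e$ is conjugate under $GL(D,T_2)$ to the projector onto
the first $|c|$ coordinates. Thus
\[
e_c(H_r(K)/p^s)\simeq(N_r(K)/p^s)^{\oplus|c|}
\]
over $\CH(K)$. By \eqref{Fnu}, the left side is isomorphic to
$F_\nu^{\oplus|c|}$. These are $\CH(K)$-modules of finite length, and the
Krull--Schmidt theorem gives $F_\nu\simeq N_r(K)/p^s$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}\label{end}
We first return from the moduli spaces to the Shimura varieties. Since $M_r$ is
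a union of $h$ copies of $S_r$, the matrix algebra $M_h(\CO)$ acts on $H_r$,
commuting with $\TT[\Gamma\times G_S]$. By the surjectivity of \eqref{surj}, it
commutes with $\End_\TT(\CV_r)$ on each $H_r(K',W)$, and hence, by descent, on
$H_r$. So $N_r=(N'_r)^{\oplus h}$, where
\[
\varinjlim_KH^{d_r}(S_{r,K},\CO)_\fm\simeq\CV_r\otimes_\TT N'_r .
\]

Let $r,r'\in\CR$. By Lemma \ref{chain}, Proposition \ref{linked} and the
Krull--Schmidt theorem, the finite set of $\CH(K)$-isomorphisms
$N'_r(K)/p^s\to N'_{r'}(K)/p^s$ is non-empty. Taking the inverse limit over
$s$, we see that the set $I(K)$ of $\CH(K)$-isomorphisms
$N'_r(K)\to N'_{r'}(K)$ is non-empty and compact.

If $K_1\subset K$, then $N'_r(K)$ is the submodule of $N'_r(K_1)$ fixed by an
idempotent of $\CH(K_1)[1/p]$, and the Hecke operators of level $K$ lie in this
algebra. Restriction thus defines continuous maps $I(K_1)\to I(K)$. Their
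inverse limit is non-empty by compactness. An element of it is a $\TT$-linear
isomorphism $N'_r\to N'_{r'}$ that commutes with the Hecke operators of every
level. As the modules are smooth and $\CO$-torsion free, it commutes with
$G_S$. We take for $N$ any one of the $N'_r$. \qed

\section{Applications to completed and coherent cohomology}
\label{consequences}

\subsection{Completed cohomology}
Let $\widetilde N(K^p)$ be the $p$-adic completion of
$\varinjlim_{K_p}N^{K_S}$, where $K=K_pK^p$. Now let $W$ be any finitely
generated $\CO$-module with a continuous action of $K_p$, and put
$N(K,W)=(\widetilde N(K^p)\otimes W)^{K_p}$. When $\CR$ contains a definite
signature, this is the $\fm$-part of the module of algebraic modular forms of
level $K$ and weight $W$.

\begin{cor}\label{completed}
Under Hypotheses \ref{hyps}, the following hold for every $r\in\CR$.
\begin{itemize}
\item[(i)] The localization at $\fm$ of the completed cohomology of $S_r$, of
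tame level $K^p$ and degree $d_r$, is isomorphic to
$\CV_r\otimes_\TT\widetilde N(K^p)$ as a module over
$\TT[\Gamma\times G(\QQ_p)]$. For any ideal $\mathfrak a\subset\TT$, its
$\mathfrak a$-torsion is a sum of $\prod_\tau\binom n{r(\tau)}$ copies of the
$G(\QQ_p)$-module $\widetilde N(K^p)[\mathfrak a]$.
\item[(ii)] We have $H^{d_r}(S_{r,K},W)_\fm\simeq\CV_r\otimes_\TT N(K,W)$. In
particular, the non-vanishing of this module, the image of $\TT$ in its
endomorphism ring, and its freeness over that image do not depend on $r$. Its
congruence modules are sums of $\prod_\tau\binom n{r(\tau)}$ copies of those of
$N(K,W)$.
\item[(iii)] If $W$ is a lattice in an algebraic representation, then
$H^{d_r}(S_{r,K},W)_\fm\otimes\Qpb$ is a direct sum of specializations of
$\CV_r$. In particular it is a semisimple Galois representation.
\end{itemize}
\end{cor}

\begin{proof}
The module $\CV_r$ is free of finite rank over $\TT$, so tensoring with it
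commutes with completion, with invariants and with $\mathfrak a$-torsion. This
gives (i), and (ii) follows by \eqref{coeff}. In (iii), the cohomology is
interior, so $\TT$ acts semisimply. Each specialization of $\CV_r$ is built
from irreducible representations by tensor operations in characteristic zero,
and is therefore semisimple.
\end{proof}

Taking $W$ irreducible over $k$ in (ii), we see that the set of Serre weights
of $\fm$ is the same in all signatures.

\subsection{Coherent cohomology}
Suppose that $p$ is unramified for the PEL datum and that $K_p$ is
hyperspecial. Let $W$ be the Weyl module of a $p$-small weight $\mu$ satisfying
the inequality $|\mu|_{\rm comp}\leq p-2$ of Lan and Suh for $S_r$, as in
\cite[\S5.1]{AH}. Let $\mathbb S^{\rm tor}_{r,K}$ be a smooth toroidal
compactification of the integral model over $\CO$. Let $\CE_w$ be the
automorphic vector bundles in the dual BGG complex of $W$. They are indexed by
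Kostant representatives $w$, and $\CE_w$ is placed in degree $l(w)$.

We recall two facts that hold in this range \cite{LS1,LS2,LP}. First, a Tate
twist of $H^{d_r}(S_{r,K},W)$ is Fontaine--Laffaille at the chosen $p$-adic
place of $L$, and corresponds Hecke-equivariantly to logarithmic de Rham
cohomology. Second, the $i$-th graded piece of the Hodge filtration is
\[
C^i_r=\bigoplus_wH^{d_r-l(w)}(\mathbb S^{\rm tor}_{r,K},\CE_w^{\rm can}),
\]
where the sum is over the $w$ of Hodge degree $i$. Let $h_i$ be the number of
such $w$.

\begin{cor}\label{coherent}
In this situation, and under Hypotheses \ref{hyps}, there are isomorphisms of
$\TT$-modules $(C_r^i)_\fm\simeq N(K,W)^{\oplus h_i}$. In particular, if $w$ is
the longest Kostant representative, the module of holomorphic forms satisfies
\[
H^0(\mathbb S^{\rm tor}_{r,K},\CE_w^{\rm can})_\fm\simeq N(K,W).
\]
\end{cor}

\begin{proof}
Let $T_1$ be the image of $\TT$ in $\End(N(K,W))$. It embeds in a finite sum of
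copies of $N(K,W)$. So for every finitely generated $T_1$-module $E$, the
Galois module $\CV_r\otimes_\TT E$ is a subquotient of a sum of copies of
$H^{d_r}(S_{r,K},W)_\fm$. It is therefore Fontaine--Laffaille, after the same
twist. Let $\mathrm{gr}^i(E)$ be the $i$-th graded piece of its covariant
Fontaine--Laffaille module, at the chosen embedding of $L$.

Morphisms of Fontaine--Laffaille modules are strict, so $\mathrm{gr}^i$ is an
exact $T_1$-linear functor. Hence
$\mathrm{gr}^i(E)=\mathrm{gr}^i(T_1)\otimes_{T_1}E$, and $\mathrm{gr}^i(T_1)$
is flat, thus free, over the local ring $T_1$. Its rank is the multiplicity of
the corresponding Hodge--Tate weight in a specialization of $\CV_r$. By
\eqref{Vr} this is $h_i$, since the Kostant representatives index the weights
of $R_r$. Now take $E=N(K,W)$. The longest representative is the only one of
its Hodge degree.
\end{proof}

Thus, when $\CR$ contains a definite signature, a freeness theorem for the
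definite unitary group, at any level prime to $p$, implies the freeness of the
coherent cohomology for every signature in the above range. At levels where
freeness fails, the modules are still isomorphic.

\section{Proof of Theorem \ref{operators}}\label{igusa}

We follow the method of \cite{XZ,vHS}. For our PEL data, the identification of
Igusa stacks can be read off from the moduli problem, and we give the argument.

Let $g$ be a Frobenius element at $\ell$, and fix the corresponding embedding
$\Qbar\to\Qbar_\ell$. Let $\Bun$ be the stack of $G_{\QQ_\ell}$-bundles on the
Fargues--Fontaine curve, over $\overline\FF_\ell$. Let $i_1$ be the inclusion
of the stratum of trivial bundles.

\subsection{Igusa stacks}
Fix a level $K$, and let $\cM_r$ be the special fiber over $\overline\FF_\ell$
of Kottwitz's integral model of $M_{r,K}$. Let $\Bun_r\subset\Bun$ be the open
substack of the classes that are admissible for the Hodge cocharacter of $S_r$.
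It is the image of the Beauville--Laszlo map from the flag variety $Fl_r$.

Zhang \cite[Definition 1.4]{Zha} defines $\Igs_r$ as the $v$-stackification of
the following prestack. Its objects over $\Spa(R,R^+)$ are the points of
$\cM_r$ with values in $R^+/\varpi$, for a pseudo-uniformizer $\varpi$ whose
choice is immaterial. Its morphisms are the quasi-isogenies compatible with the
additional structures. The rational Dieudonn\'e module defines a map
$\pi_r:\Igs_r\to\Bun_r$. By \cite[Theorem 1.3]{Zha}, the fiber product
$\Igs_r\times_{\Bun}Fl_r$ is the good reduction locus of $M_r$ at infinite
level at $\ell$, compatibly with the Hecke action.

Let $\Lambda=\CO/p^s$, and let $T_{R_r}$ be the Hecke operator of \cite{FS}
attached to $R_r$. The functor $i_1^*T_{R_r}$ depends only on the restriction
of a sheaf to $\Bun_r$. As is shown in \cite[\S8]{DHKZ}, the fiber product
description gives an isomorphism
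\begin{equation}\label{formula}
i_1^*T_{R_r}(R\pi_{r,*}\Lambda)\simeq
\varinjlim_{K_\ell}R\Gamma(M_{r,K_\ell K^\ell},\Lambda)[d_r](d_r/2).
\end{equation}
It is equivariant for $G(\QQ_\ell)$ and for the Weil group of the completion of
$L$, and it is natural in $\Lambda$ and in the tower of levels prime to $\ell$.
For definite $r$ the flag variety is a point, and \eqref{formula} is the
description of the basic Igusa variety as a Shimura set.

The definition of a quasi-isogeny with additional structure involves only
$V\otimes\af^\ell$, and not the signature. We can therefore define a stack
$\pi:\Igs\to\Bun$ in the same way as $\Igs_r$, using $\coprod_{r\in\CR}\cM_r$
in place of $\cM_r$.

\begin{lem}\label{glue}
For each $r\in\CR$, we have $\Igs_r=\pi^{-1}(\Bun_r)$.
\end{lem}

\begin{proof}
By construction, $\Igs_r$ is a full substack of $\pi^{-1}(\Bun_r)$. Let
$\Spa(R,R^+)$ be strictly totally disconnected, and let $\mathcal A$ be an
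$R^+/\varpi$-point of some $\cM_{r'}$ whose bundle lies in $\Bun_r$. We must
show that $\mathcal A$ is locally quasi-isogenous to a point of $\cM_r$.

Let $\Spa(C,C^+)$ be a connected component. Let $\mathsf k$ be the residue
field of $C$, which is algebraically closed. The image $\mathsf k^+$ of $C^+$
is a valuation ring of $\mathsf k$. The bundle over this component is
classified by the isocrystal of $\mathcal A_{\mathsf k}$, which is therefore
admissible for $r$. By the converse to Mazur's inequality \cite{Ga}, this
isocrystal contains an $\CO_F$-stable Dieudonn\'e lattice of signature $r$ that
is self-dual up to a scalar. We obtain an $\ell$-power quasi-isogeny from
$\mathcal A_{\mathsf k}$ to a point of $\cM_r(\mathsf k)$.

The scheme of such quasi-isogenies, with bounded degree and denominator, is
proper over $\cM_{r'}$. So ours extends over $\mathsf k^+$. Now $\mathsf k^+$
is the filtered colimit of the rings $\CO^+(U)/\varpi^{1/\ell^j}$, where
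$j\geq0$ and $U$ runs over the open and closed neighborhoods of the component.
By finite presentation, the quasi-isogeny extends over one of these rings.
\end{proof}

Put $\CF=R\pi_*\Lambda$. Since $\Bun_r$ is open, Lemma \ref{glue} shows that
$\CF$ restricts to $R\pi_{r,*}\Lambda$ on $\Bun_r$. Let
$\mathcal P=i_{1,!}(\text{c-Ind}_{K_\ell}^{G(\QQ_\ell)}\CO)$, with $K_\ell$
hyperspecial. Taking derived $K_\ell$-invariants in \eqref{formula}, we find
\begin{equation}\label{hom}
H^{d_r}(M_{r,K},\Lambda)(d_r/2)=\Hom(\mathcal P,T_{R_r}\CF)
\end{equation}
in $D_{\rm lis}(\Bun,\CO)$, with the same $\mathcal P$ and $\CF$ for all
$r\in\CR$.

\subsection{The spectral action}
The fundamental group of $\hG$ is torsion free. So by \cite[Theorem X.0.1]{FS},
the category of perfect complexes on the stack $[Z^1(W_{\QQ_\ell},\hG)/\hG]$ of
$L$-parameters over $\CO$ acts on $D_{\rm lis}(\Bun,\CO)$. The vector bundle
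attached to $R_r$ acts as $T_{R_r}$, and the tautological action of the Weil
group on this bundle induces its action on $T_{R_r}$.

Evaluation of a parameter at $g$ maps this stack to $[\hG\sigma/\hG]$. Under
pullback, $\widetilde R_r$ becomes the bundle attached to $R_r$, and
$\varphi_r$ becomes the tautological action of $g^m$. Thus $B$ acts by natural
transformations on the functor $\bigoplus_rT_{R_r}$, and hence on the direct
sum of the groups \eqref{hom}. Properties (i) and (iii) follow, with the
convention of Remark \ref{signs}.

The spherical Hecke algebra at $\ell$ acts on \eqref{hom} through
$\End(\mathcal P)$, so it commutes with $B$. Changes of $s$ and $K_S$, the
action of $G_S$, and the Hecke operators away from $S\cup\{\ell\}$ are induced
by morphisms between the sheaves $\CF$. They commute with $B$ by naturality. We
can therefore localize at $\fm$ and pass to the limit to obtain the action on
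$H$.

Finally, an element $a\in A$ is an endomorphism of the unit object, so it acts
through an endomorphism of the identity functor of $D_{\rm lis}(\Bun,\CO)$. Its
action on \eqref{hom} can be computed on $\mathcal P$, and is thus that of a
spherical Hecke operator. The eigenvalue of this operator on an unramified
$\Qpb$-representation is the value of $a$ at the image of $g$ under the
Fargues--Scholze parameter. This is the Satake parameter, since the
construction is compatible with class field theory for tori and with parabolic
induction \cite[\S\S IX.6--IX.7]{FS}. This proves (ii). \qed

\appendix
\section{Residual representations with large image}

\begin{prop}\label{large}
Suppose that $p>n^3[F^+:\QQ][L:\QQ]$, and that the projective image of
$\Gal(\Qbar/F)$ under $\bar\rho$ lies between $PSL(n,\FF_q)$ and
$PGL(n,\FF_q)$, for some power $q$ of $p$. Then Hypotheses \ref{hyps} hold.
\end{prop}

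No independence of the conjugates $\bar\rho_\tau$ is assumed.

\begin{proof}
The simple group $P=PSL(n,\FF_q)$ is generated by elements of order $p$. As
$p>[L:\QQ]$, it lies in the projective image of $\Gamma$. As $p>n$, it would
stabilize each block of a system of imprimitivity. Since it acts irreducibly,
(a) follows.

Let $J$ be the derived group of the image of $\Gamma$ in
$\prod_{\tau\in\Sigma}PGL(n,\FF_q)$. It is a subdirect product of copies of
$P$. So $J\simeq P^j$ for some $j$, and the projection to each $\tau$-component
factors through one of the $j$ factors. The group $\Gamma_\QQ$ acts on $J$ by
conjugation. For $a\in\FF_p^\times$, put
\[
z(a)=\mathrm{diag}(a^{n-1},a^{n-3},\dots,a^{1-n})\in P,
\]
and embed it diagonally in $J=P^j$. Choose a lift
$\gamma_a\in[\Gamma,\Gamma]$ of this element.

Every automorphism of $P$ is the product of an inner automorphism with
diagonal, field and graph automorphisms, and the last three kinds fix all the
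$z(a)$. Hence a given $\sigma$ has a lift $g$ that centralizes all the
$z(a)\in J$. For the same reason, after conjugating $\bar\rho_\tau$ we may
assume that the $\tau$-component of $z(a)\in J$ is the diagonal matrix $z(a)$.
Since $(p-1)/2>n$, the centralizer of $z(\FF_p^\times)$ in $PGL(n)$ is the
diagonal torus. So $\bar\rho_\tau(g^m)$ is diagonal.

The ratios of the eigenvalues of $\bar\rho_\tau((g\gamma_a)^m)$ are therefore
of the form $u_{\tau,i,i'}\,a^{2m(i'-i)}$, for $i<i'$, with $u_{\tau,i,i'}$
independent of $a$. By duality we need only consider $\tau\in\Phi$. The number
of $a$ for which one of the ratios equals $1$ is at most
\[
[F^+:\QQ]\sum_{i<i'}2m(i'-i)=\tfrac13[F^+:\QQ]\,m\,(n^3-n)<p-1 .
\]
This proves (b). For $\sigma=1$ we can start with $g=1$. The resulting element
$\gamma_a$ has trivial cyclotomic character, so it also satisfies (c).
\end{proof}

\end{document}
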